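\documentclass{article}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\pp}{\mathfrak p}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\head}[1]{\begin{center}{\Large #1}\end{center}}
\begin{document}
\title{A demonstration of a theorem on the terms that survive in the odd powers of Euler's product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\head{Summarium}
{\small Almost all coefficients of Euler's product, and of its cube, are zero. Serre found the even powers with this property and left the odd powers open. It is shown here that, for every odd multiple $r>3$ of $3$, a positive proportion of the coefficients of the $r$-th power are nonzero. The proof passes through a second theorem: every newform of level $2$, of any weight, has nonzero central value for a positive proportion of its quadratic twists. The exponents $5$ and $11$ are also settled. The other exponents greater than $1$ and prime to $6$ are not.}

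\bigskip

Euler derived his recurrence for the sums of divisors from the expansion
\[
s=(1-x)(1-x^2)(1-x^3)\cdots=1-x-x^2+x^5+x^7-\cdots,
\]
in which nearly every term has cancelled. Jacobi found the same behaviour in $s^3$. Call a series \emph{lacunary} if the exponents that occur in it have density zero. One then asks which powers $s^r$ are lacunary. Serre proved that for even $r>0$ the answer is $r=2,4,6,8,10,14,26$.\footnote{J.-P. Serre, Sur la lacunarit\'e des puissances de $\eta$, Glasgow Math. J. 27 (1985).} No odd $r\ge5$ is expected, but as far as I know this had not been proved for any infinite family of exponents.

For odd $r$ the series is a modular form of half-integral weight, and its coefficients are governed by central values of quadratic twists of $L$-functions. One needs a positive proportion of these values to be nonzero, which is a weak form of Goldfeld's conjecture. For a general form, Ono and Skinner obtained $\gg X/\log X$ nonzero values up to $X$.\footnote{Invent. Math. 134 (1998).} Positive proportions have been reached for special forms by combining a congruence modulo $3$ with the Davenport--Heilbronn theorem. This method is due to James, Vatsal and Kohnen, and was extended by Kriz and Li.\footnote{K. James, J. Amer. Math. Soc. 11 (1998); V. Vatsal, Duke Math. J. 98 (1999); W. Kohnen, J. reine angew. Math. 508 (1999); D. Kriz and C. Li, Forum Math. Sigma 7 (2019).} Kohnen's work is the closest to what follows. It applies in arbitrarily large weight, but it yields only at least one good eigenform in a space. The space containing $s^r$ has dimension about $r/24$, and one good eigenform is not enough, since it might not occur in $s^r$.

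I shall treat every eigenform at once. The new step is Proposition 5. It says that on the $3$-adic sphere two Hecke operators have only two independent common eigenfunctions modulo $3$ of the relevant symmetry. Eigenforms of all weights therefore reduce to combinations of these two functions. Proposition 4 connects the two functions with $s^5$ and $s^{11}$, and Propositions 1 to 3 control those series by counting cubic fields.

Put $q=e^{2\pi iz}$ and $\eta(z)=q^{1/24}\prod(1-q^n)$, and let $\chi_D$ be the Kronecker symbol. The identities of Euler and Jacobi read
\begin{equation}\label{EJ}
\eta(24z)=\sum_{b\ge1}\chi_{12}(b)q^{b^2},\qquad
\eta(8z)^3=\sum_{b\ge1}\chi_{-4}(b)\,b\,q^{b^2}.
\end{equation}
Write $c_5(n)$, $c_{11}(n)$, $c_9(n)$, $c_{15}(n)$ for the coefficients of $q^n$ in $\eta(24z)^5$, $\eta(24z)^{11}$, $\eta(8z)^9$, $\eta(8z)^{15}$. Two sets of positive integers will recur:
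\begin{itemize}
\item $\NN_5$ consists of the squarefree $n\equiv5\pmod{24}$ for which no cubic field has discriminant $n$ or $4n$.
\item $\NN_{11}$ consists of the squarefree $n\equiv11\pmod{24}$ for which $3$ splits completely in no cubic field of discriminant $-n$ or $-4n$.
\end{itemize}

Let $H$ be the algebra of rational Hamilton quaternions, with norm $N$, and let $\OO$ be the Hurwitz order. Pure quaternions are identified with vectors in $\Q^3$. The rotation $x\mapsto\alpha x\alpha^{-1}$ is written $[\alpha]$. For pure $w$,
\begin{equation}\label{rot}
[1+w]x=\frac{(1-w\cdot w)x+2\,w\times x+2(w\cdot x)w}{1+w\cdot w}.
\end{equation}
The group $\Gamma=SO_3(\Z)$ has order $24$. Its subgroup $\Gamma'=[\OO^\times]$ of index $2$ is generated by the cyclic shift of the coordinates and the changes of two signs. Let $\sgn$ be the character of $\Gamma$ with kernel $\Gamma'$.

I use the classical theorem of Gauss and Venkov.\footnote{For an exposition see J. Ellenberg, P. Michel and A. Venkatesh, Linnik's ergodic method and the distribution of integer points on spheres.} Let $m>3$ be squarefree. A vector $x\in\Z^3$ with $x\cdot x=m$ embeds the integers of $\Q(\sqrt{-m})$ in $\OO$. An ideal then generates a left ideal $\OO\alpha$, and $x\mapsto[\alpha]x$ defines a free action of the class group on the $\Gamma'$-orbits of such vectors. The action is transitive if $m$ is even. If $m\equiv3\pmod 8$ it has two orbits, distinguished by $\chi_{-4}(x_1x_2x_3)$.

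\head{Proposition 1}
{\em Let $n\equiv5\pmod{24}$ be squarefree. Let $h^+$ be the narrow class number of $\Q(\sqrt n)$, and $(t,u)$ the least positive solution of $t^2-nu^2=4$. Then
\[
c_5(n)\equiv-h^+\chi_{-4}(tu)\pmod3 .
\]
In particular $3\nmid c_5(n)$ for $n\in\NN_5$.}\footnote{Propositions 1 and 2 resemble the refined class number formulas of Gross. Sums of $\sigma((n-b^2)/4)$ taken along cycles of forms occur in Zagier's work on real quadratic zeta values. The link between the parity of $u$ and cubic fields is in P. Stevenhagen, On a problem of Eisenstein, Acta Arith. 74 (1996).}

\head{Demonstration}

The form $\eta(6z)^4$ belongs to the elliptic curve $y^2=x^3+1$, which has a rational point of order $3$. For $m$ prime to $6$ its $m$-th coefficient is therefore congruent modulo $3$ to the sum of divisors $\sigma(m)$. Also $\chi_{12}(b)\equiv\chi_{-4}(b)b$. Multiplying $\eta(24z)^4$ by Euler's series gives
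\[
c_5(n)\equiv\sum_{0<b<\sqrt n,\ b\text{ odd}}\chi_{-4}(b)\,b\,\sigma\Big(\frac{n-b^2}4\Big)
\equiv\sum_{(a,b,c)}\chi_{-4}(b)\,b\,(a-c)\pmod 3 .
\]
The last sum runs over the binary quadratic forms $(a,b,c)$ of discriminant $n$ with $a>0>c$, and it is four times the preceding sum. In these forms $a,b,c$ are odd. Since $b^2-ac\equiv2\pmod3$, we also have $3\nmid ac$ and $3\mid b(a+c)$.

Pass from such a form to a new one $(a',b',c')$ by the following rule:
\[
\begin{array}{llll}
(a,\ b+2a,\ a+b+c)&\text{if }a+b+c<0,&\text{with matrix }R=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right),&e=1;\\[3pt]
(a+b+c,\ b+2c,\ c)&\text{if }a+b+c>0,&\text{with matrix }L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right),&e=-1.
\end{array}
\]
By reduction theory this permutes our forms in $h^+$ cycles. The product of the matrices around the cycle that starts at $(a,b,c)$ is the automorph
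\[
M=\begin{pmatrix}(t-bu)/2&-cu\\ au&(t+bu)/2\end{pmatrix}.
\]
The congruences noted above give, in both cases,
\[
ab+a'b'\equiv b(a-c)-e\pmod3,\qquad \chi_{-4}(b')=-\chi_{-4}(b).
\]
The terms $\chi_{-4}(b)(ab+a'b')$ cancel around a cycle. So the cycle contributes $E=\sum\chi_{-4}(b)e$ to $c_5(n)$ modulo $3$.

Modulo $2$ we have $R^2=L^2=1$, and $U=RL$ has order $3$ with inverse $LR$. The cycle has even length, because $\chi_{-4}(b)$ alternates. A consecutive pair of steps with signs $e_1,e_2$ has product $U^{e_2-e_1}$. Hence $M\equiv U^{-\chi_{-4}(b)E}\pmod 2$, where $b$ belongs to the starting form. The explicit matrix shows that $M\equiv U^{\chi_{-4}(b)\chi_{-4}(tu)}$. Thus $E\equiv-\chi_{-4}(tu)\pmod 3$ for every cycle, which proves the formula.

The narrow class number of the order of conductor $2$ is $h^+$ if $u$ is odd and $3h^+$ if $u$ is even. So if $3\mid c_5(n)$, this class number is divisible by $3$. The ring class field then contains a cubic field of discriminant $n$ or $4n$.

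\head{Proposition 2}
{\em Let $n\equiv11\pmod{24}$ be squarefree, and let $K=\Q(\sqrt{-n})$ have class number $h$. Let $o$ be the order of $\pp=(3,1+\sqrt{-n})$ in the class group, and let $\beta$ generate $\pp^o$. Then $3\nmid c_{11}(n)$ if and only if $3\nmid h/o$ and $\beta\notin\Z+2\OO_K$. In particular $3\nmid c_{11}(n)$ for $n\in\NN_{11}$.}

\head{Demonstration}

The quotient $\OO/\OO(1+i)$ is the field $\F_4$, and in it $i=j=k=1$. An isomorphism $\F_4^\times\to\Z/3$ gives a function $\log$ on the quaternions of odd norm. On a unit $\gamma$, the value $\log\gamma$ records the cyclic permutation of the axes effected by $[\gamma]$.

Consider the $h$ orbits of vectors with $x\cdot x=n$ and $\chi_{-4}(x_1x_2x_3)=1$. For all these vectors $(1+x)/2$ has the same image in $\F_4$. So $\log\beta$ does not depend on the embedding, and it vanishes exactly when $\beta\in\Z+2\OO_K$. Each orbit contains exactly one vector $x\equiv(1,1,0)\pmod3$. Write it as $x=(a,b,3w)$ with $a-b=3t$.

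Put $\alpha=1+i+j$. Then $N\alpha=3$, $\log\alpha=0$, and $\alpha\equiv1+x\pmod 3$, so that $\OO\pp=\OO\alpha$. Hence $\pp$ sends $x$ to the representative $[\gamma_x\alpha]x$, for a suitable unit $\gamma_x$. By \eqref{rot},
\[
[\alpha]x=(b+t+2w,\ b+2t-2w,\ -2t-w)\equiv(1+e,\ 1-e,\ e)\pmod 3,
\]
where $e=t-w$. The coordinate divisible by $3$ is the third, second or first according as $e\equiv0,1,2$. Since $[\gamma_x]$ returns it to the third place, $\log\gamma_x=\pm e$, with a sign independent of $x$.

The action of $\pp$ has $h/o$ cycles. The product of the elements $\gamma_x\alpha$ around a cycle commutes with the starting vector and generates $\OO\pp^o$, so it equals $\pm\beta$. Therefore
\[
\frac ho\log\beta=\pm\sum_x(t-w)\quad\text{in }\Z/3 .
\]
Exchanging $a$ and $b$ shows that $\sum t=0$. The sign condition on $x$ says that $w=-\chi_{-4}(ab)\chi_{-4}(|w|)|w|$. By \eqref{EJ}, $-\sum w$ is then the coefficient of $q^n$ in $\eta(24z)^2\eta(72z)^3$, a series congruent to $\eta(24z)^{11}$ modulo $3$. This proves the first assertion.

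The class group of the order $\Z+2\OO_K$ has order $3h$. Its quotient by the class of $\pp$ has order $3h/o$ if $\beta$ lies in this order, and $h/o$ otherwise. If $3\mid c_{11}(n)$, the quotient thus has order divisible by $3$. Class field theory then gives a cubic field of discriminant $-n$ or $-4n$ in which $3$ splits completely.

\head{Proposition 3}
{\em The set $\NN_5$ has lower density at least $\frac12$ among the squarefree integers congruent to $5$ modulo $24$. The same holds for $\NN_{11}$ among those congruent to $11$.}

\head{Demonstration}

I use the Davenport--Heilbronn theorem with local conditions.\footnote{M. Bhargava, A. Shankar and J. Tsimerman, Invent. Math. 193 (2013), Theorem 8.} For each place $v$ let $\Sigma_v$ be a set of cubic \'etale algebras over $\Q_v$. Suppose that for all large $p$ it contains every algebra that is not totally ramified. Then the number of cubic fields with these completions and absolute discriminant at most $X$ is asymptotic to
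\[
\frac X2\sum_{E\in\Sigma_\infty}\frac1{|\mathrm{Aut}\,E|}\ \prod_p\Big(\frac{p-1}p\sum_{E\in\Sigma_p}\frac1{\mathrm{Disc}_p(E)\,|\mathrm{Aut}\,E|}\Big).
\]

We count the fields that exclude some $n\le X$. At $p\ge5$ they are not totally ramified, which gives the factor $C=\prod_{p\ge5}(1-p^{-2})$. At $2$ the completion is either $\Q_2$ times the unramified quadratic field, or $\Q_2(\sqrt[3]2)$. In the second case the absolute discriminant runs up to $4X$. So the prime $2$ contributes $\frac12(\frac12+4\cdot\frac14)=\frac34$.

For $\NN_5$ the infinite place contributes $\frac1{12}$ and the prime $3$ contributes $\frac23\cdot\frac12$. For $\NN_{11}$ they contribute $\frac14$ and $\frac23\cdot\frac16$. In both cases there are $(C/48+o(1))X$ fields, while the progression contains $(C/24+o(1))X$ squarefree integers. Each field excludes only one $n$.

\head{Proposition 4}
{\em Let $n\equiv5$ or $11\pmod{24}$ be squarefree. A vector $x\in\Z^3$ with $x\cdot x=2n$ has a unique cyclic shift $(a,c,b)$ with $a,b$ odd. Put
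\[
\varepsilon(x)=\begin{cases}\chi_8(a)(-1)^{c/4}&(n\equiv5),\\ \chi_{-8}(a)\chi_{-4}(b)\chi_{-4}(c/2)&(n\equiv11).\end{cases}
\]
If $\kappa\in(H\otimes\Q_2)^\times$ and both $x$ and $[\kappa]x$ are such vectors, then
\begin{equation}\label{genus}
\varepsilon([\kappa]x)=(N\kappa,-2n)_2\ \varepsilon(x),
\end{equation}
where $(\ ,\ )_2$ is the Hilbert symbol. Further, let
\[
P_3=x_1x_2x_3,\qquad P_6=(x_1^2-x_2^2)(x_2^2-x_3^2)(x_3^2-x_1^2),
\]
and let $\sum'$ run over the $\Gamma'$-orbits of these vectors. Then, modulo $3$,
\[
\begin{array}{lll}
\sum'\varepsilon P_6/9\equiv-c_5(n),&\sum'\varepsilon P_3=0&\text{if }n\equiv5,\\[3pt]
\sum'\varepsilon P_3/9\equiv-c_{11}(n),&\sum'\varepsilon P_6=0&\text{if }n\equiv11.
\end{array}
\]}

\head{Demonstration}

Let $x_*=\lambda(1,3,0)$ with $\lambda^2=n/5$ in the first case, and $x_*=\lambda(1,1,2)$ with $\lambda^2=n/3$ in the second. Here $\lambda\in1+4\Z_2$, and $x_*\cdot x_*=2n$. Every $x$ equals $[\kappa]x_*$ for some $\kappa$. The symbol $(N\kappa,-2n)_2$ depends only on $x$, because the centralizer of $x_*$ is $\Q_2(\sqrt{-2n})$. This function of $x$ satisfies \eqref{genus}, and in particular it is invariant under cyclic shifts.

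For $x=(a,c,b)$ we may take $\kappa=x+x_*$, whose norm is $2(2n+x\cdot x_*)$. Up to a sign depending only on $n$, the symbol is then
\[
\chi_{-8}(10+a+3c)\quad\text{or}\quad\chi_8(6+a+c+2b)
\]
in the two cases. In the first $4\mid c$, and the expression equals $\varepsilon(x)$. In the second $c\equiv2\pmod4$, and it equals $-\varepsilon(x)$. This proves \eqref{genus}.

The function $\varepsilon$ is even in the first case and odd in the second, so the two sums stated to be zero vanish. The group $\Gamma'$ acts freely, since $2n$ is neither a square nor three times a square. Hence $\sum'$ is a quarter of the sum over the vectors $(a,c,b)$.

Put $\tau=8z$, and let $\eta_1,\eta_2,\eta_3$ be $\eta(\frac{\tau+1}2),\eta(\frac\tau2),\eta(2\tau)$. Their product is a constant times $\eta(\tau)^3$. The modular group permutes the Weber functions $\eta_\nu/\eta(\tau)$ up to constants.

In the case $n\equiv11$, Jacobi's identity shows that the three series
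\[
\sum\chi_{-8}(a)\,a\,q^{a^2/2},\qquad\sum\chi_{-4}(b)\,b\,q^{b^2/2},\qquad\sum\chi_{-4}(c)\,c\,q^{2c^2}
\]
are constant multiples of $\eta_1^3,\eta_2^3,\eta_3^3$. Their product is $8\eta(\tau)^9$, and so $\sum'\varepsilon P_3=4c_9(n)$. Write $\eta(8z)^3=J-3\eta(72z)^3$. All exponents in $J$ are $\equiv1\pmod3$, and $J\equiv\eta(24z)\pmod3$. The part of the cube with exponents $\equiv2\pmod3$ is $-9J^2\eta(72z)^3$. Hence $c_9(n)/9\equiv-c_{11}(n)$.

In the case $n\equiv5$, the series
\[
\sum\chi_8(a)q^{a^2/2},\qquad\sum_{b\text{ odd}}q^{b^2/2},\qquad\sum(-1)^cq^{8c^2}
\]
are constant multiples of $\eta(\tau)^2/\eta_\nu$, by identities of Gauss. Since $P_6$ is a Vandermonde determinant in the squares, $\sum'\varepsilon P_6$ is a fixed multiple of the coefficient of $q^n$ in their Wronskian. The Wronskian has weight $\frac{15}2$ for the modular group and begins with $q^5$. Its quotient by $\eta(\tau)^{15}$ is holomorphic, invariant up to a character, and finite at the cusp, so it is constant.\footnote{This is Macdonald's identity for the root system $A_3$.} Comparing at $n=5$ gives $\sum'\varepsilon P_6=-144c_{15}(n)$. Finally $\eta(8z)^{15}\equiv\eta(24z)^5\pmod3$.

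\head{Proposition 5}
{\em Let $S=\{x\in\Z_3^3:x\cdot x=1\}$, and form the sums of rotations
\[
A=\sum_{w\in\{\pm i,\pm j,\pm k\}}[1+3w],\qquad B=\sum_{w=\pm i\pm j\pm k}[1+3w],
\]
acting on functions on $S$ by composition. Let $\varphi:S\to\overline\F_3$ be locally constant, with $\varphi(\gamma x)=\sgn(\gamma)\varphi(x)$ for $\gamma\in\Gamma$. If $\varphi$ is an eigenfunction of $A$ and of $B$, then it is a linear combination of the reductions of $P_3/9$ and $P_6/9$.}

\head{Demonstration}

The sphere $S$ consists of six residue discs, permuted transitively by $\Gamma$. The disc $S_1$ around $e_1=(1,0,0)$ consists of the points $(x_1,3u,3v)$, where $u,v\in\Z_3$ are arbitrary and $x_1\equiv1\pmod9$. Its stabilizer in $\Gamma$ is generated by the quarter turn $\rho=[1+i]$. The polynomials $P_3$ and $P_6$ transform by $\sgn$, and on $S_1$ the functions $P_3/9$ and $P_6/9$ reduce to $uv$ and $v^2-u^2$. So it is enough to work on $S_1$, with $\varphi\circ\rho=-\varphi$.

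The kernel $G_1$ of $SO_3(\Z_3)\to SO_3(\F_3)$ is a uniform pro-$3$ group, generated by $t_1,t_2,t_3=[1+3i],[1+3j],[1+3k]$. Let $\Lambda=\F_3[[G_1]]$, with augmentation ideal $I$. By Lazard's theorem,\footnote{J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Chapter 7. Such graded rings are a familiar tool in the mod $p$ Langlands programme. The study of Hecke operators as nilpotent operators modulo a small prime goes back to Serre and Tate, and to Nicolas and Serre.} the ordered monomials in the $t_\nu-1$ form a topological basis adapted to the powers of $I$, and
\[
\gr\Lambda=\F_3[\xi_1,\xi_2,\xi_3]
\]
is a commutative polynomial ring. Here $\xi_\nu$ is the symbol (leading term) of $t_\nu-1$. The symbol of $[1+3w]-1$ is $w\cdot\xi$ when $w\not\equiv0$, and conjugation by $\Gamma$ rotates the $\xi_\nu$.

The group $G_1$ is transitive on $S_1$, and $t_1$ topologically generates the stabilizer of $e_1$. Let $\delta$ be the point mass at $e_1$. The module $\mathcal M=\Lambda\delta$ of $\F_3$-valued measures on $S_1$ has topological basis $(t_3-1)^l(t_2-1)^m\delta$, and $\gr\mathcal M=\F_3[\xi_2,\xi_3]$.

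Put $a=A-6$ and $b=(B-8)-(A-6)$. Both lie in $I$, so they act nilpotently on locally constant functions. They therefore annihilate the eigenfunction $\varphi$. We now find their symbols.

The inverse of $g=[1+3w]$ is $[1-3w]$, and $g+g^{-1}-2=g^{-1}(g-1)^2$. Hence $a$ has symbol $\xi_1^2+\xi_2^2+\xi_3^2$. The symbol of $B-8$ is the sum of $(w\cdot\xi)^2$ over the four diagonals. This is four times the same polynomial, so $b\in I^3$. The element $b$ commutes with $\Gamma$. The only cubic forms fixed by the changes of two signs are the multiples of $\xi_1\xi_2\xi_3$, and $\rho$ changes their sign. Hence $b\in I^4$.

To find the symbol of $b$ on $\mathcal M$, reduce $(u,v)$ modulo $9$. By \eqref{rot}, $t_3$ and $t_2^{-1}$ act on $(\Z/9)^2$ as the translations $Y$ and $Z$ by $(\frac15,0)$ and $(0,\frac15)$. Thus $\mathcal M/I^5\mathcal M$ is identified with the group ring of $(\Z/9)^2$ modulo terms of degree $5$ in $Y-1$ and $Z-1$. Again by \eqref{rot}:
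\begin{itemize}
\item the rotations in $A$ send $e_1$ to itself twice, and to the points with $(u,v)=(\pm\frac15,0),(0,\pm\frac15)$;
\item those in $B$ send it to the eight points $(\pm\frac27,\pm\frac17),(\pm\frac17,\pm\frac27)$.
\end{itemize}
Modulo $9$ we have $\frac27=4\cdot\frac15$ and $\frac17=2\cdot\frac15$. Put $y=Y+Y^{-1}-2$ and $z=Z+Z^{-1}-2$, each of degree $2$. Then $A\delta=6+y+z$, and up to terms of degree $6$,
\begin{align*}
B\delta&=(Y^4+Y^{-4})(Z^2+Z^{-2})+(Y^2+Y^{-2})(Z^4+Z^{-4})\\
&=(2+y+2y^2)(2+z+z^2)+(2+y+y^2)(2+z+2z^2)\\
&=8+y+z+2yz .
\end{align*}
So $b\delta$ has leading term $2yz$. It follows that $a$ and $b$ act on $\gr\mathcal M$ as multiplication by
\[
\xi_2^2+\xi_3^2\qquad\text{and}\qquad2\,\xi_2^2\xi_3^2 .
\]

The polynomials in $\xi_2,\xi_3$ on which $\rho=-1$ are generated, over the ring generated by these two elements, by $\xi_2\xi_3$ and $\xi_2^2-\xi_3^2$. Let $\mathcal M^-$ be the part of $\mathcal M$ on which $\rho=-1$. It is a direct summand, since $\rho$ has order $4$, and $a,b$ preserve it. By successive approximation, the closure of $a\mathcal M^-+b\mathcal M^-$ has codimension at most $2$ in $\mathcal M^-$. The function $\varphi$ is determined by a continuous linear form on $\mathcal M^-$ that vanishes on this subspace. So the possible $\varphi$ form a space of dimension at most $2$.

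Finally, each element of $G_1$ acts on $(u,v)$ modulo $3$ by a translation. The two sets of points listed above are invariant under changing the sign of either coordinate and under exchanging the coordinates. Hence $a$ and $b$ annihilate $uv$ and $v^2-u^2$, and these two functions span the space.

\head{Proposition 6}
{\em Let $f$ be any newform of weight $2k+2$ on $\Gamma_0(2)$, with Atkin--Lehner eigenvalue $\omega$. Then $L(f\otimes\chi_D,k+1)\ne0$ for every discriminant $D$ in the appropriate entry of the following table:
\[
\begin{array}{c|cc}
&k\text{ even}&k\text{ odd}\\ \hline
\omega=+1&D=n,\ \ n\in\NN_5&D=-n,\ \ n\in\NN_{11}\\
\omega=-1&D=3n,\ \ n\in\NN_{11}&D=-3n,\ \ n\in\NN_5
\end{array}
\]
In particular, a positive proportion of the quadratic twists of $f$ have nonzero central value.}

\head{Demonstration}

Let $\pi$ be the automorphic representation of $PGL_2(\A)$ attached to $f$ if $\omega=1$, and to $f\otimes\chi_{-3}$ if $\omega=-1$. In both cases $\pi_2$ is the twist of the Steinberg representation by the unramified character of order $2$, and $\pi_3$ is a principal series.

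Let $\mathbf G=H^\times/\Q^\times$, and let $\pi'$ be the Jacquet--Langlands transfer of $\pi$ to $\mathbf G$. Its component at $2$ is the character $(-1)^{v_2(N\alpha)}$. Its finite part is realized on locally constant functions $F$ from $\mathbf G(\A_{\rm fin})$ to the harmonic homogeneous polynomials of degree $k$, with
\[
F(\gamma g)(\gamma x)=F(g)(x)\qquad(\gamma\in\mathbf G(\Q)).
\]
For real $x$, the function $g\mapsto F(g_{\rm fin})(g_\infty x)$ is an automorphic form in $\pi'$. Since $\OO$ has class number one, $\mathbf G(\A_{\rm fin})=\mathbf G(\Q)\prod_p[\OO_p^\times]$. For odd $p$ we have $[\OO_p^\times]=SO_3(\Z_p)$.

We first attach to $\pi'$ a function on $S$. The stabilizer of $e_1$ in $\mathbf G(\Q_3)\cong PGL_2(\Q_3)$ is the compact torus $T=\Q_3(i)^\times/\Q_3^\times$. It acts simply transitively on the projective line, so every principal series has a nonzero $T$-fixed vector. Choose $F\ne0$ in $\pi'$, fixed by $T$ and by $SO_3(\Z_p)$ for all $p\ge5$. It is determined by its restriction to $SO_3(\Z_3)$. For $y=ge_1\in S$, with $g\in SO_3(\Z_3)$, put $F_y=F(g)$. Fix an isomorphism $\mathbb C\cong\overline\Q_3$, and define
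\[
\varphi(y)=F_y(y).
\]
There are only finitely many polynomials $F_y$, so $\varphi$ is continuous with values in a finite extension of $\Q_3$. It is not zero, since a nonzero homogeneous polynomial cannot vanish on an open subset of $S$. Scale $F$ so that the maximum of $|\varphi|$ is $1$.

Let $\alpha\in\OO$ have norm prime to $3$. Let $[\alpha]_3$ be its image at the place $3$, and $[\alpha]'$ its image at the other finite places. The transformation law of $F$ gives
\[
\varphi([\alpha]y)=F([\alpha]_3\,g)([\alpha]y)=F\big(g\,[\alpha]'^{\,-1}\big)(y).
\]
Taking $\alpha$ of norm $1$ or $2$ shows that $\varphi(\gamma y)=\sgn(\gamma)\varphi(y)$ for $\gamma\in\Gamma$. Summing over the $\ell+1$ classes $\OO^\times\alpha$ of prime norm $\ell\ge5$ gives the Hecke operator at $\ell$, so $\varphi$ is an eigenfunction of this sum.

For $\ell=5$ the classes are represented by $1+2w$ with $w\in\{\pm i,\pm j,\pm k\}$. For $\ell=7$ they are represented by $2+w$ with $w=\pm i\pm j\pm k$. (Within each list the elements are congruent modulo $2\OO$ and distinct up to sign, hence inequivalent.) In the respective cases,
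\[
(1+w)(1+2w)=-(1-3w),\qquad(1+w)(2+w)=-(1-3w),
\]
and $[1+w]\in\Gamma$ has sign $-1$ in the first and $+1$ in the second. So $\varphi$ is an eigenfunction of $A$ and $B$. By Proposition 5, its reduction is
\begin{equation}\label{red}
\overline\varphi=\mu_3P_3/9+\mu_6P_6/9,\qquad(\mu_3,\mu_6)\ne(0,0).
\end{equation}

We next express a toric period through $\varphi$. Let $n\equiv5$ or $11\pmod{24}$ be squarefree. Write $-8n=d_0d$, with $(d_0,d)=(-8,n)$ in the first case and $(8,-n)$ in the second. Choose $x_0\in\Z^3$ with $x_0\cdot x_0=2n$, and put $K=\Q(x_0)$. Let $\psi=\chi_{d_0}\circ N$ be the corresponding genus character of $K$. Take $\sqrt{2n}\in1+3\Z_3$, and choose $g_0\in SO_3(\Z_3)$ with $g_0e_1=x_0/\sqrt{2n}$.

The function $t\mapsto F(tg_0)(x_0)$ on the finite ideles of $K$ factors through the class group. Waldspurger's theorem on toric periods\footnote{J.-L. Waldspurger, Compositio Math. 54 (1985).} therefore says that
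\begin{equation}\label{per}
\sum_{t\in{\rm Cl}(K)}\psi(t)F(tg_0)(x_0)\ne0\quad\Longrightarrow\quad L(\tfrac12,\pi\otimes\chi_{d_0})\,L(\tfrac12,\pi\otimes\chi_d)\ne0 .
\end{equation}
Write $t=\gamma^{-1}\kappa$ with $\gamma\in H^\times$ and $\kappa\in\prod\OO_p^\times$, and put $x=[\gamma]x_0$. At every $p$ we have $x=[\kappa_p]x_0$. By the theorem of Gauss and Venkov, $x$ runs once through the $\Gamma'$-orbits of integer vectors of norm $2n$. Moreover,
\[
F(tg_0)(x_0)=(\sqrt{2n})^k\,\varphi(x/\sqrt{2n}),\qquad
\psi(t)=(N\kappa_2,d_0)_2=\varepsilon(x)\varepsilon(x_0).
\]
The last equality follows from \eqref{genus}, because $N\kappa_2$ is a unit and $d\equiv1\pmod4$. So the sum in \eqref{per} is a unit times $\sum'\varepsilon(x)\varphi(x/\sqrt{2n})$. By \eqref{red} and Proposition 4, the latter reduces to $-\mu_6c_5(n)$ in the first case and to $-\mu_3c_{11}(n)$ in the second.

Propositions 1 and 2 now give two possibilities. If $\mu_6\ne0$, then $L(\frac12,\pi\otimes\chi_n)\ne0$ for all $n\in\NN_5$. If $\mu_3\ne0$, then $L(\frac12,\pi\otimes\chi_{-n})\ne0$ for all $n\in\NN_{11}$. In terms of $f$, the assertion thus holds for at least one of the two entries in the row of the table belonging to $\omega$.

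For $D$ in either entry of that row, $\omega\chi_D(2)=-1$. The sign of the functional equation of $f\otimes\chi_D$ is
\[
(-1)^{k+1}\omega\,\chi_D(-2)=(-1)^kD/|D| ,
\]
and it must be $+1$ for the entry that holds. This selects the stated column. The last assertion follows from Proposition 3.

\head{Proposition 7,\\or,\\the Principal Theorem}
{\em Let $r>3$ be an odd multiple of $3$. There is a constant $C_r>0$ such that, for all large $X$, at least $C_rX$ of the first $X$ coefficients of
\[
\big((1-x)(1-x^2)(1-x^3)\cdots\big)^r
\]
are different from zero.}

\medskip
Some remarks on the scope of this theorem:

1. Together with the theorems of Jacobi and Serre, it decides every positive exponent divisible by $3$. Such a power is lacunary only for $r=3$ and $r=6$.

2. The proof applies equally to $\eta^3$, $\eta^9$, $\eta^{15}$ or $\eta^{21}$ multiplied by any nonzero modular form of level one, except for the constant multiples of $\eta^3$.

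3. The conclusion also holds for $r=5$ and $r=11$, directly by Propositions 1 to 3.

4. I have not proved it for the other exponents $r>1$ prime to $6$. Their newforms have level $6$, and the argument at the prime $3$ in Proposition 6 does not reach the twists they require.

\head{Demonstration}

Write $r=3m+24j$ with $m\in\{1,3,5,7\}$, and put $k=(r-3)/2$, so that $(-1)^k=\chi_{-4}(m)$. The form $\eta(8z)^r$ lies in the space
\[
V=\{\eta(8z)^{3m}h(8z):\ h\text{ a modular form of level one and weight }12j\}.
\]
The elements of $V$ are cusp forms of weight $r/2$ and level $64$, supported on exponents $n\equiv m\pmod8$. I use two published results.

The first is Yang's theorem.\footnote{Y. Yang, Modular forms of half-integral weights on $SL(2,\Z)$, Nagoya Math. J. 215 (2014).} The space $V$ is stable under the Hecke operators $T(p^2)$ for odd $p$. As a Hecke module it is isomorphic to the span of the twists $f\otimes\chi_{-4}$, where $f$ runs over the newforms of weight $2k+2$ on $\Gamma_0(2)$ with $\omega=-\chi_8(m)$. So $V$ has a basis of eigenforms with distinct systems of eigenvalues. Some polynomial in the Hecke operators therefore sends $\eta(8z)^r$ to a nonzero eigenform $g=\sum a(n)q^n$, belonging to one such $f$.

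The second is Waldspurger's theorem on Fourier coefficients.\footnote{J.-L. Waldspurger, J. Math. Pures Appl. 60 (1981), Corollaire 2.} Let $n_1,n_2\equiv m\pmod8$ be squarefree, so that their ratio is a square in $\Q_2$, and put $D_\nu=(-1)^kn_\nu$. Then
\[
a(n_1)^2\,n_2^{k+1/2}L(f\otimes\chi_{D_2},k+1)=a(n_2)^2\,n_1^{k+1/2}L(f\otimes\chi_{D_1},k+1).
\]
Since $g$ is a nonzero eigenform supported on odd exponents, $a(n_1)\ne0$ for some squarefree $n_1$. Hence $a(n_2)\ne0$ whenever $L(f\otimes\chi_{D_2},k+1)\ne0$.

For $m=1,3,5,7$, the relevant entry of the table in Proposition 6 consists respectively of the discriminants
\[
3\NN_{11},\qquad-\NN_{11},\qquad\NN_5,\qquad-3\NN_5 .
\]
In each case $D$ has sign $(-1)^k$, and $|D|$ is squarefree and congruent to $m$ modulo $8$. By Proposition 3, therefore, $a(n)\ne0$ for a set of squarefree $n$ of positive lower density.

Write $\eta(8z)^r=\sum c(n)q^n$. The coefficient of $q^n$ in the image of a form under $T(p^2)$ involves only its coefficients at $np^2$, $n$ and $n/p^2$. So there is a bound $t_0$, independent of $n$, such that for squarefree $n$ the number $a(n)$ is a linear combination of the $c(nt^2)$ with integers $1\le t\le t_0$. Each squarefree $n\le X$ with $a(n)\ne0$ thus supplies a nonzero coefficient $c(nt^2)$ with $nt^2\le t_0^2X$, and different $n$ supply different coefficients. The nonzero $c(n)$ consequently have positive lower density. Since $\eta(8z)^r$ is $q^{r/3}$ times the $r$-th power of Euler's product at $x=q^8$, the theorem follows.

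\end{document}
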